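\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\1{{\mathbf 1}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cH{{\mathcal H}}
\def\cT{{\mathcal T}}
\def\cW{{\mathcal W}}

\begin{document}

\title[Cover time of the Lorentz gas]{A limit law for the cover time\\ of the periodic Lorentz gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_N$ be the time that a particle in a planar periodic Lorentz gas with finite horizon needs to hit every scatterer of an $N\times N$ torus. We prove that, after a deterministic shift $\kappa N^2\log N$, the law of $T_N$ agrees asymptotically with that of the cover time of a Wiener sausage. For isotropic diffusion, the Brownian limit theorem of Dembo, Rosen and Zeitouni then gives a randomly shifted Gumbel limit for $T_N$. The same invariance principle holds for every irreducible planar lattice walk with mean zero and exponential tails.
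\end{abstract}

\maketitle

\section{Introduction}

This paper determines how long a billiard particle takes to touch every obstacle of a large periodic table. Fix finitely many bounded convex open sets in the plane, with $C^3$ boundaries of nowhere vanishing curvature, and call their $\Z^2$-translates \emph{scatterers}. Assume that the scatterers have disjoint closures and that every line meets one of them (finite horizon). A particle moves among them at unit speed and reflects elastically. The only randomness is in its initial position and direction, which may have any absolutely continuous law. Its position at time $t$, divided by $\sqrt t$, converges in law to a centered Gaussian vector with a nondegenerate covariance matrix $\Sigma$ \cite{BS,Young}.

Let $T_N$ be the first time at which the particle has hit every scatterer modulo $N\Z^2$. Let $\cT_N$ be the first time at which the Wiener sausage of radius $1$ around a Brownian motion with covariance $\Sigma$ covers $\R^2/N\Z^2$.

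\begin{theorem}\label{main}
There is a constant $\kappa\in\R$, depending only on the scatterers, such that
\begin{equation}
\lim_{N\to\infty}\ \sup_{t}\left|\P(T_N\le t)-\P(\cT_N+\kappa N^2\log N\le t)\right|=0 .
\end{equation}
Moreover, $T_N/(N\log N)^2\to 2/(\pi\sqrt{\det\Sigma})$ in probability.
\end{theorem}

Write $C_\epsilon$ for the time a standard Brownian motion needs to come within $\epsilon$ of every point of $\R^2/\Z^2$. Dembo, Rosen and Zeitouni \cite[Theorem 1.1]{DRZ} prove that there is a positive finite random variable $X_\star$ such that, for every $z\in\R$,
\[
\lim_{\epsilon\to0}\P\left(\sqrt{2\pi C_\epsilon}\le 2|\log\epsilon|-\tfrac12\log|\log\epsilon|+z\right)=\E\exp(-X_\star e^{-2z}).
\]
If $\Sigma=\sigma^2\mathrm{Id}$, then $\cT_N$ has the law of $N^2C_{1/N}/\sigma^2$. Squaring gives the following.

\begin{corollary}\label{cor}
If $\Sigma=\sigma^2\mathrm{Id}$, then for every $z\in\R$,
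\[
\lim_{N\to\infty}\P\left(\frac{\pi\sigma^2\,T_N}{N^2\log N}-2\log N+\log\log N\le z\right)
=\E\exp\left(-e^{\pi\sigma^2\kappa}X_\star e^{-z}\right).
\]
\end{corollary}

This applies to every table that is invariant under a quarter turn, for example disks of radius $0.4$ centered on $\Z^2$ together with disks of radius $0.2$ centered on $\Z^2+(\frac12,\frac12)$. Isotropy is needed only because \cite{DRZ} treats the square torus. The proof of Theorem \ref{main} does not use \cite{DRZ}. It gives no closed formula for $\kappa$.

Questions about covering by planar random walk go back to Erd\H{o}s and Taylor \cite{ET}. Dembo, Peres, Rosen and Zeitouni \cite{DPRZ} found the leading order of the cover times of the torus and the disk. Hough and Peres \cite{HP} then proved a law of the iterated logarithm for the covered radius. Their constant is the same for simple random walk and for the Wiener sausage, but each model needs its own excursion estimate. Finer results have also been obtained one model at a time. The second order term on the torus is due to Belius and Kistler \cite{BK} for Brownian motion and to Abe \cite{Abe} for simple random walk. Tightness on the sphere is proved in \cite{BRZ}, and a limit law in wired domains in \cite{LS}. Zhou \cite{Zhou} gives a limit law for simple random walk on the torus, in which the random factor is the total mass of a critical Gaussian multiplicative chaos. Theorem \ref{walk} below shows that the limits in \cite{DRZ} and \cite{Zhou} can differ only by a translation, so this description carries over to Corollary \ref{cor}. For the Lorentz gas, the local limit theorem \cite{SV}, the local time at a scatterer \cite{DSV} and the number of scatterers visited \cite{Pene09} are understood. We know of no earlier asymptotic formula for $T_N$.

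Strong approximation cannot give Theorem \ref{main}: a spatial error as small as $\log N$ already moves the cover time by order $N^2\log N\log\log N$. Instead we keep one Brownian path and change, scale by scale, the way it paints its surroundings. This is a Lindeberg replacement. By a formula of Russo type, the effect of a change is governed by the picture near the last unpainted spot. The main work is to show that this picture has a limit law which does not depend on the time (Lemma \ref{last}). The derivative of the covering probability with respect to the painting rule is then a constant multiple of its time derivative, so a change of rule only shifts the cover time. Comparing two derivatives through pivotal events is an idea from percolation \cite{AG}, as are ratio limit theorems for such events \cite{GPS}. The decoupling of excursions follows \cite{Lawler,DPRZ,HP}, and the barrier argument follows \cite{Bramson,BK}. The billiard enters through Young's tower \cite{Young} and a regeneration construction found in \cite{Lalley,Kor,CDKM}.

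There are two further sections. Section 2 deduces Theorem \ref{main} from two lemmas about painting by Brownian motion. Section 3 proves those lemmas, with the excursion estimates placed last.

\section{Asymptotic results for the Lorentz gas}

We first introduce the class of processes to which the invariance principle applies.

\begin{definition}
Let $\mathcal L$ be a finite set of labels. A \emph{decorated walk} is given by i.i.d.\ pairs $(X_n,A_n)$, where $X_n\in\Z^2$ and $A_n$ is a finite subset of $\Z^2\times\mathcal L$. Put $S_n=X_1+\dots+X_n$. The $n$th step covers $S_{n-1}+A_n$. We require that $\E X_1=0$, that the possible values of $X_1$ generate the group $\Z^2$, that every label occurs in $A_1$ with positive probability, and that $|X_1|+\max\{|x|:(x,l)\in A_1\}$ has a finite exponential moment (with $\max\emptyset=0$).
\end{definition}

Such a walk is recurrent and irreducible. An ordinary random walk has one label and $A_n=\{0\}$.

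\begin{theorem}\label{walk}
The conclusions of Theorem \ref{main} hold when $T_N$ is the number of steps a decorated walk needs to cover $(\Z^2/N\Z^2)\times\mathcal L$ and $\Sigma$ is the covariance of $X_1$.
\end{theorem}

After applying $\Sigma^{-1/2}$, we work with a standard Brownian motion $W$ and a lattice $\Gamma$ of covolume $v$. Points of $\Gamma$ are \emph{sites}. Fix a closed fundamental parallelogram $\square$ with a vertex at $0$, and call $x+\square$ the \emph{cell} of the site $x$. We write $D(x,r)$ for an open disk and $D(r)=D(0,r)$. The constants $c,C$ may change from line to line. In statements about brushes they depend only on $\Gamma$, as does the large constant $b_0$ below.

\begin{definition}
Let $\ell\ge1$. Cut $W$ into \emph{pieces} at the times $\theta+\ell\Z$, where $\theta$ is independent and uniform on $[0,\ell)$. The \emph{phase} at time $t$ is $t-\theta$ modulo $\ell$. A \emph{brush} of period $\ell$ assigns to each piece a random compact set, its \emph{stroke}. The strokes are independent given $W$ and $\theta$. The law of a stroke depends only on its piece, by a rule that commutes with translations by $\Gamma$. The brush has \emph{parameters} $\rho\ge\sqrt\ell+\operatorname{diam}\square$ and $b\in\Z$, $b\ge\max(b_0,\log\rho)$, if:
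\begin{itemize}
\item[1.] every point of a stroke is within distance $\rho$ of its piece;
\item[2.] a piece started within distance $\sqrt\ell$ of a site has, with probability at least $1/b$, a stroke containing the cell of that site.
\end{itemize}
\end{definition}

The Wiener sausage is a brush of any period. Start $W$ uniformly on $\R^2/N\Gamma$, and let $F(t)$ be the probability that the strokes of the pieces contained in $[0,t]$ cover this torus. Set
\[
K=\log N,\qquad \lambda=\frac\pi v,\qquad x(t)=\Big(\frac{2\pi t}{vN^2}\Big)^{1/2}.
\]
Define $t_\pm$ by $x(t_\pm)=2K\pm K^{1/100}$, and define the window
\[
\cW=\{t:|x(t)-2K|\le 2K^{1/100}\}.
\]
In this range, changing $t$ by $O(N^2K)$ changes $x(t)$ by $O(1)$.

\begin{lemma}\label{single}
For every brush, $F(t_-)\to0$ and $F(t_+)\to1$. For each $s>0$,
\[
\limsup_{N\to\infty}\ \sup_t\,[F(t+sN^2K)-F(t)]\le\lambda s.
\]
\end{lemma}

In particular, errors of size $o(N^2K)$ in a cover time are harmless.

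Call a piece \emph{tame} if its diameter is at most $\rho$. Two brushes $q_0,q_1$ are \emph{compatible} if they share $\ell,\rho,b$ and use the same rule on pieces that are not tame. For a piece with a given starting point, let $\mu_i$ be the joint law of its endpoint and stroke under $q_i$, restricted to the event that it is tame. For $0<\delta\le1$, we say that the brushes are \emph{$(\delta,u)$-close} if, for all starting points and events $A$,
\begin{equation}\label{close}
|\mu_0(A)-\mu_1(A)|\le\delta\left(\min\{\mu_0(A),\mu_1(A)\}+e^{-u}\right).
\end{equation}
Every compatible pair is $(1,0)$-close.

\begin{lemma}\label{compare}
Let $q_0,q_1$ be compatible brushes with covering probabilities $F_0,F_1$.
\begin{itemize}
\item[(a)] There is $\kappa\in\R$ such that $\sup_t|F_0(t)-F_1(t+\kappa N^2K)|\to0$.
\item[(b)] Suppose they are $(\delta,u)$-close with $u\ge b^{C}$, and put
\[
\Theta=b^C(\rho^2/\ell)\left(\delta+\exp(-u^c)\right).
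\]
Then we may take $|\kappa|\le\Theta$. If also $b\le(\log K)^2$, then for every interval $I\subset\cW$ of length $N^2$,
\[
\Big|\frac1{|I|}\int_I(F_0-F_1)\,dt\Big|\le\Theta+C(\rho^2/\ell)\exp(-K^c).
\]
\item[(c)] If they are $(\delta,u)$-close and $\rho\le N^{0.9}$, then on $\cW$,
\[
|F_0-F_1|\le C(K^3\delta\rho^2/\ell+N^3e^{-u}).
\]
\end{itemize}
\end{lemma}

Both lemmas are proved in Section 3.

\subsection{Establishing the invariance principle for decorated walks}

In this subsection constants may depend on the walk. We may assume that it is aperiodic. Indeed, making each step idle with probability $\frac12$ halves $\Sigma$ and turns $T_N$ into $2T_N+O_\P(\sqrt{T_N})$.

Divide $\square$ into closed parallelograms with disjoint interiors, one for each label. Covering all labelled sites then means painting the whole torus. Let $[z]$ be the site whose half-open cell contains $z$, and put $\rho_\ell=\ell^{0.55}$.

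Fix a large power of two $\ell_0$. We define brushes $\cH_\ell$ for $\ell=\ell_0/2,\ell_0,2\ell_0,\dots$, starting with the Wiener sausage $\cH_{\ell_0/2}$. For $\ell\ge\ell_0$, consider a piece of duration $\ell$ from $z$ to $z'$.
\begin{itemize}
\item If its diameter exceeds $\rho_\ell$, apply $\cH_{\ell/2}$ to each half.
\item Otherwise, sample $\ell$ steps of the decorated walk from $[z]$, conditioned to end at $[z']$. The stroke is the set they paint if that set lies in $D(z,\rho_\ell)$, and is empty if not.
\end{itemize}

Let $\mu^{(\ell)}$ be the following reference law for an endpoint and a stroke. Run the unconditioned walk for $\ell$ steps from $[z]$, and record a uniform point in the cell of its final position together with the set painted. The local limit theorem for aperiodic mean zero walks with exponential tails \cite[Theorem 2.3.11]{LL} states that, for $x\in\Gamma$ with $|x|\le c\ell$,
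\[
\P(S_\ell=x)=\frac{v}{2\pi\ell}\exp\left\{-\frac{|x|^2}{2\ell}+O\Big(\frac1{\sqrt\ell}+\frac{|x|^3}{\ell^2}\Big)\right\}.
\]
Hence, on $\{|z'-z|\le\rho_\ell\}$, the Brownian endpoint and the set painted by the conditioned walk have density $1+O(\ell^{-0.35})$ with respect to $\mu^{(\ell)}$. The probability that the Brownian piece, the unconditioned walk or its painted set reaches distance $\rho_\ell/3$ is $O(\exp(-c\ell^{0.1}))$. So the law $\mu$ of the endpoint and stroke under $\cH_\ell$ satisfies
\begin{equation}\label{ref}
|\mu(A)-\mu^{(\ell)}(A)|\le C\ell^{-0.35}\mu^{(\ell)}(A)+C\exp(-c\ell^{0.1}).
\end{equation}
Two successive runs of $\mu^{(\ell/2)}$ produce $\mu^{(\ell)}$. Therefore (\ref{ref}) also holds for $\cH_{\ell/2}$, viewed as a brush of period $\ell$, when $\ell>\ell_0$.

A walk started within $2\sqrt\ell$ of a site hits it in $\ell/4$ steps with probability at least $c/\log\ell$. This is because the expected number of visits is at least $c$, while it is $O(\log\ell)$ when the walk starts at the site. The walk then paints the whole cell in a bounded number of steps with positive probability. We conclude that, for $\ell>\ell_0$, the brushes $\cH_{\ell/2}$ and $\cH_\ell$ are compatible and $(\delta,u)$-close with
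\[
\rho=\rho_\ell,\qquad b=\lceil C\log\ell\rceil,\qquad \delta=C\ell^{-0.35},\qquad u=c\ell^{0.1}.
\]
For $\ell=\ell_0$ they are compatible for some $b$.

Write $F_\ell$ for the covering probability of $\cH_\ell$, and $F_W(t)=\P(\cT_N\le t)$. Viewing $\cH_\ell$ with period $2\ell$ replaces $F_\ell(t)$ by a number between $F_\ell(t-4\ell)$ and $F_\ell(t)$. By Lemma \ref{compare}(a) and (b), there are constants $\kappa_\ell$ with
\begin{equation}\label{shifts}
\sup_t|F_W(t)-F_\ell(t+\kappa_\ell N^2K)|\to0,\qquad |\kappa_\ell-\kappa_{\ell/2}|\le C\ell^{-1/5}.
\end{equation}
Let $\kappa=\lim_\ell\kappa_\ell$.

Choose a power of two $\ell_N\in[N^{1.6},2N^{1.6}]$, and let $I\subset\cW$ have length $N^2$. Sum the bounds of Lemma \ref{compare}(b) over periods up to $K^{100}$, and those of Lemma \ref{compare}(c) over the remaining periods up to $\ell_N$. The changes of period contribute $O(\ell_N/N^2)$. For fixed $\ell$ we get
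\begin{equation}\label{tele}
\Big|\frac1{|I|}\int_I(F_\ell-F_{\ell_N})\,dt\Big|\le C\ell^{-1/5}+o(1).
\end{equation}
At period $\ell_N$ there are $O(N^{0.4}K^2)$ pieces. By (\ref{ref}), each can be coupled with $\ell_N$ steps of the walk with failure probability $O(N^{-0.56})$. So (\ref{tele}) remains true with $\P(T_N\le t)$ in place of $F_{\ell_N}(t)$.

Now use (\ref{shifts}) and Lemma \ref{single}, and let $\ell\to\infty$. Uniformly in $I$, the average over $I$ of $\P(T_N\le t)-F_W(t-\kappa N^2K)$ tends to zero. A monotone function lies between its averages over adjacent intervals, so Lemma \ref{single} turns this into uniform convergence inside the window. Outside the window it follows from monotonicity. Finally, $t_\pm\sim(2/\pi)vN^2K^2$ and $v=(\det\Sigma)^{-1/2}$. This proves Theorem \ref{walk}. \qed

\subsection{Establishing that the Lorentz gas is a decorated walk}

We use three known facts about the finite horizon billiard.

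\smallskip
\noindent(L1) \emph{Young's tower} \cite{Young}, see also \cite{SV}. The tower, taken modulo stable curves, has a base $(\Omega,\mathsf m)$ with a countable partition into \emph{letters}. The return map $\mathsf f$ preserves the probability measure $\mathsf m$ and sends each letter bijectively onto $\Omega$. There are $\beta<1$ and a metric of diameter at most $1$ on $\Omega$ such that the inverse branches contract by $\beta$ and the logarithms of their Jacobians are $C_0$-Lipschitz. Each letter $a$ determines a list of $R(a)$ consecutive scatterers, relative to the starting cell, and a displacement $X(a)\in\Z^2$. The variable $R$ has exponential tails. After an a.s.\ finite initial segment, the itinerary of the particle is read from the letters of $\omega,\mathsf f\omega,\mathsf f^2\omega,\dots$, where the law of $\omega$ is absolutely continuous with respect to $\mathsf m$.

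\smallskip
\noindent(L2) \emph{Aperiodicity} \cite{SV}, see also \cite[Sections 2 and 3]{Pene19}. For $\vartheta\notin2\pi\Z^2$, the powers of the transfer operator of the tower, twisted by the character $\vartheta$ of the change of cell, tend to zero. In particular, if $\Delta_n$ is the change of cell over $n$ collisions of the stationary tower, then
\[
\E[e^{i\vartheta\cdot\Delta_n};\ \text{the orbit is in the base at times $0$ and $n$}]\to0.
\]

\noindent(L3) \emph{Flight times.} By the law of the iterated logarithm \cite{Chernov}, the $n$th collision occurs at time $n\bar\tau+O(n^{2/3})$ a.s., where $\bar\tau$ is the mean free path.

\smallskip
We cut the sequence of letters into i.i.d.\ words, as in \cite{Lalley,Kor,CDKM}. Choose $L$ with $L':=\beta L+C_0<L$. Suppose $\omega$ has a density whose logarithm is $L$-Lipschitz. Then its first letter is $a$ with probability at most $e^L\mathsf m(a)$. Given that letter, $\mathsf f\omega$ has a density $\psi$ with $\log\psi$ being $L'$-Lipschitz, and so $\psi\ge e^{-L'}$. Write $\psi=\eta+(1-\eta)\psi'$. For a small fixed $\eta>0$, the Lipschitz constant of $\log\psi'$ is at most $L'/(1-\eta e^{L'})\le L$.

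Thus, starting from $\mathsf m$, we may toss an $\eta$-coin after each letter. On heads the word ends and we restart from $\mathsf m$, independently of the past. On tails we continue from $\psi'$. The words are i.i.d., with a geometric number of letters. Each letter has a uniformly exponential tail for $R$ given the past, so the number of collisions in a word has an exponential moment.

Let $X_n$ be the displacement of the $n$th word and $A_n$ its set of scatterers. These have exponential tails because flights are bounded. Every label occurs, and $\E X_1=0$ because the particle has no drift. Each single letter is a word with positive probability. If the $X(a)$ generated a proper subgroup of $\Z^2$, some $\vartheta\notin2\pi\Z^2$ would satisfy $e^{i\vartheta\cdot X(a)}=1$ for all $a$. The expectation in (L2) would then be the probability of being in the base at times $0$ and $n$. Its Ces\`aro limit is positive, a contradiction. Hence $(X_n,A_n)$ is a decorated walk.

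Next we allow for the initial law. By recurrence, the walk covers any fixed finite set in $O_\P(1)$ steps. So with probability tending to one, a finite initial segment changes the cover time only by its own duration. An absolutely continuous law for the sequence of words can be approximated in total variation by one whose density depends on finitely many words. Conditioning on those words shows that Theorem \ref{walk} holds, with the same constant, for the number of words the particle needs to hit all scatterers.

By (L3), the first $n$ words take time $an+O(n^{2/3})$ for a constant $a>0$. So $T_N$ is $a$ times this number of words, up to $o_\P(N^2)$. Also, the central limit theorem shows that $X_1$ has covariance $a\Sigma$. The sausage with that covariance has cover time $\cT_N/a$, and Theorem \ref{main} follows. \qed

\section{Asymptotic results for Brownian brushes}

We first state a lemma about the last unpainted spot and derive Lemmas \ref{single} and \ref{compare} from it. Its proof takes up the rest of the paper.

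Two standard facts will be used repeatedly. First, up to time $CN^2K^2$ and from any start, the expected time in a disk of radius $r\ge1$ is at most $Cr^2K^2$. The expected number of pieces starting in a disk of radius $4\rho$ is at most $CK^2\rho^2/\ell$, since a piece stays within $\rho$ of its start with probability at least $c$. By Kac's moment formula,
\begin{equation}\label{occ}
\P(\text{either quantity exceeds $s$ times its bound})\le Ce^{-cs}.
\end{equation}
Second, the Green function $G$ of the torus satisfies $G(z)=\log(N/|z|)+O(1)$ everywhere, and $G(z)=-\log|z|+\mathrm{const}+O(|z|^2/N^2)$ near $0$. Away from $0$,
\begin{equation}\label{green}
G(W_t)-\lambda t/N^2\quad\text{is a local martingale.}
\end{equation}

A site is \emph{vacant} if its cell is not entirely painted. Let $V_t$ be the set of vacant sites at time $t$. Within a small disk we order the sites lexicographically. A \emph{local functional} is a function of the pieces that meet a fixed disk about $0$, together with their strokes. For such a functional $\varphi$, put
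\[
M_t(\varphi,r)=N^2\,\E[\varphi;\ V_t\subset D(r),\ 0\text{ is the first site of }V_t].
\]
By translation invariance, $M_t(1,r)$ is the probability that $V_t$ is nonempty and lies within distance $r$ of its first site. Let $r^*=N\exp(-2K^{0.99})$.

Let $\nu$ be the number of pieces starting in $D(4\rho)$. Suppose that pieces are \emph{marked} according to a rule that depends on the piece and its stroke, and that a piece is marked with probability at most $e^{-u}$ from any starting point. Define
\[
\cA_u=\{\nu>u\rho^2/\ell\}\cup\{\text{a marked piece starts in }D(4\rho)\}.
\]

\begin{lemma}\label{last}
Parts (a) and (b) concern a fixed brush.
\begin{itemize}
\item[(a)] $F(t_-)\to0$ and $F(t_+)\to1$. Uniformly on $\cW$, the probability that $V_t$ meets $D(W_t,r^*)$ tends to zero.
\item[(b)] There are positive linear maps $\varphi\mapsto\Lambda(\varphi,r)$ on bounded local functionals, with $\Lambda(1,r)\uparrow1$ as $r\to\infty$, and functions $w=w_N\ge0$, with the following property. Uniformly over intervals $I\subset\cW$ of length $O(N^2K)$, we have $\int_Iw=O(N^2K)$ and
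\begin{align*}
\int_IM_t(\varphi,r)\,dt&=\Lambda(\varphi,r)\int_Iw+o(N^2K),\\
\int_IM_t(1,r^*)\,dt&\le\int_Iw+o(N^2K).
\end{align*}
\item[(c)] There are $c_1,C_1$, depending only on $\Gamma$, such that $\Lambda(\1_{\cA_u},r)\le\exp(-u^{c_1})$ for $u\ge b^{C_1}$. If also $b\le(\log K)^2$ and $u\le K/2$, then for intervals $I\subset\cW$ with $|I|\ge N^2$,
\[
\int_IM_t(\1_{\cA_u},7\rho)\,dt\le C|I|\exp(-u^{c_1}).
\]
\end{itemize}
\end{lemma}

\subsection{Proofs of Lemmas \ref{single} and \ref{compare}}

\begin{proof}[Proof of Lemma \ref{single}]
Start $W$ at distance at least $r^*/2$ from $0$, so that $G(W_0)=o(K)$. Let $\tau$ be the hitting time of $\overline{D}(2\rho)$, and let $T=sN^2K$. Since $\E|G(W_T)|=O(1)$, optional stopping in (\ref{green}) gives $\P(\tau\le T)=\lambda\E[\tau\wedge T]/(N^2K)+o(1)$. Hence
\begin{equation}\label{hit}
\lambda s-\lambda^2s^2-o(1)\le\P(\tau\le T)\le\lambda s+o(1).
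\end{equation}
A vacant site stays vacant until $W$ comes within $2\rho$ of it. So the lemma follows from (\ref{hit}) and Lemma \ref{last}(a).
\end{proof}

The same estimate identifies the time derivative of $F$. Once $W$ is within $2\rho$ of a site, recurrence and the second property of a brush show that all cells within a fixed distance $r$ are painted in a further time $N^2$, with probability $1-o(1)$. Two vacant sites at distance at least $r^*$ are both approached in time $sN^2K$ with probability at most $2\lambda^2s^2+o(1)$. Therefore
\begin{align*}
\lambda sM_t(1,r)-Cs^2-o(1)&\le F(t+sN^2K)-F(t)\\
&\le\lambda sM_t(1,r^*)+Cs^2+o(1).
\end{align*}
Integrate over $I=[t_1,t_2]\subset\cW$, of length $O(N^2K)$, and divide by $sN^2K$. By Lemma \ref{single}, the middle term becomes $F(t_2)-F(t_1)+O(s)+o(1)$. Apply Lemma \ref{last}(b), and let $N\to\infty$, $r\to\infty$ and $s\to0$ in that order. We obtain, uniformly in $I$,
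\begin{equation}\label{dt}
F(t_2)-F(t_1)=\frac{\lambda}{N^2K}\int_Iw+o(1).
\end{equation}

\begin{proof}[Proof of Lemma \ref{compare}]
For $0<p<1$, the mixture $q_p=(1-p)q_0+pq_1$ is a brush with the same parameters. Write $F_p$ and $\mu_p$ for the corresponding objects, and put $\bar p=\min(p,1-p)$. For the $i$th tame piece, let $z_i$ be its starting point and let $\zeta_i$ be the value of $d(\mu_1-\mu_0)/d\mu_p$ at its endpoint and stroke. Then $|\zeta_i|\le1/\bar p$.

Condition on the phase, the endpoints of all pieces, which pieces are tame, and the strokes of the others. The strokes of the tame pieces are then independent, their laws are affine in $p$, and each $\zeta_i$ has mean zero. Let $U$ be the unpainted set at time $t$. Differentiating the product measure gives $-\partial_pF_p(t)=\sum_i\E[\zeta_i;U\ne\emptyset]$. The $i$th stroke lies in $\overline D(z_i,2\rho)$, so the event $\{U\not\subset\overline D(z_i,2\rho)\}$ does not depend on that stroke and contributes zero. Put
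\[
\xi=\sum_i\zeta_i\1\{U\subset\overline D(z_i,2\rho)\}.
\]
If $U\ne\emptyset$ and $\xi\ne0$, then $V_t$ has diameter at most $6\rho$, and only pieces starting within $4\rho$ of its first site contribute. So $\xi$ acts as a local functional, and
\begin{equation}\label{russo}
-\partial_pF_p(t)=\E[\xi;U\ne\emptyset]=M_t(\xi,7\rho).
\end{equation}

Applying (\ref{close}) to $\{\zeta>s\}$ and to $\{\zeta<-s\}$ shows that each has probability at most $\delta e^{-u}/(s-\delta)$ when $s>\delta$. Using (\ref{close}) once more gives $\E[|\zeta|;|\zeta|>2\delta]\le4e^{-u}$. There are at most $N^3$ pieces. By (\ref{occ}), the maximum of $\nu$ over all translates has mean at most $CK^3\rho^2/\ell$. These bounds and (\ref{russo}) prove (c).

Now mark a piece if $|\zeta|>3\delta/\sqrt{\bar p}$. This has probability at most $e^{-u(p)}$, where $u(p)=u+\frac12\log(1/\bar p)$, and
\begin{equation}\label{xibound}
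|\xi|\le\nu\left(3\delta\bar p^{-1/2}+\bar p^{-1}\1_{\cA_{u(p)}}\right).
\end{equation}
Lemma \ref{last}(c) gives
\begin{equation}\label{numoment}
\frac1{|I|}\int_IM_t(\nu^2,7\rho)\,dt\le b^C(\rho^2/\ell)^2 .
\end{equation}
For values of $\nu\ell/\rho^2$ between $K/2$ and $K^4$ we used the tail bound at $K/2$, and for larger values (\ref{occ}) with a union bound. Let $\chi(s)=1$ for $s<b^{C_1}$ and $\chi(s)=\exp(-s^{c_1}/2)$ otherwise. The function
\[
B(p)=b^C(\rho^2/\ell)\left(\delta\bar p^{-1/2}+\bar p^{-1}\chi(u(p))\right)
\]
is integrable on $(0,1)$. If $u\ge b^{C_1}$, its integral is at most $\Theta$, for suitable constants in $\Theta$. By (\ref{xibound}), (\ref{numoment}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{dom}
\frac1{|I|}\int_I|\partial_pF_p|\,dt\le B(p)+C(\rho^2/\ell)\,\bar p^{-1}\exp(-K^c).
\end{equation}
We integrate this over $\bar p\ge N^{-10}$ and use $|\partial_pF_p|\le N^3$ elsewhere. This proves the second assertion of (b).

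For (a), fix the brushes and $p$. The bounds in Lemma \ref{last}(c) for $\Lambda$ show that the limit
\[
a(p)=\lambda^{-1}\lim_{n\to\infty}\Lambda(\xi\1\{\nu\le n\},7\rho)
\]
exists. The argument that gave (\ref{dom}) shows $|a(p)|\le B(p)$, after enlarging $C$. The truncation can be removed uniformly in $N$ by (\ref{numoment}). So (\ref{russo}), Lemma \ref{last}(b) and (\ref{dt}) yield
\begin{equation}\label{transport}
\int_{t_1}^{t_2}\partial_pF_p\,dt=-a(p)N^2K\,[F_p(t_2)-F_p(t_1)]+o(N^2K).
\end{equation}

Put $\kappa(p)=\int_0^pa$. Let $I$ have length $sN^2K$ and satisfy $|x(t)-2K|\le\frac32K^{1/100}$ throughout. The function
\[
p\mapsto\frac1{|I|}\int_IF_p(t+\kappa(p)N^2K)\,dt
\]
is absolutely continuous. By (\ref{transport}), its derivative tends to zero for almost every $p$. By (\ref{dom}), the derivative is bounded by $(1+1/s)B(p)$ plus a term whose integral tends to zero, where we again treat $\bar p<N^{-10}$ separately. So the values at $p=0$ and $p=1$ differ by $o(1)$, uniformly in $I$. Letting $s\to0$ and using Lemma \ref{single} proves (a) with $\kappa=\kappa(1)$. Also $|\kappa|\le\int B$, which completes (b).
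\end{proof}

\subsection{Excursion estimates}

The estimates of this subsection are uniform over brushes. A \emph{scale} is an integer $k\ge b^{10}$; since $b\ge b_0$, all scales are large. Put
\[
r_s=e^{s-b^2},\qquad g=g_k=(\log k)^2 .
\]
A \emph{$k$-excursion} around $x$ runs from a hit of $\partial D(x,r_{k-g})$ to the next hit of $\partial D(x,r_k)$. The center is $0$ unless stated otherwise. A \emph{visit} runs from a hit of $\partial D(r_{k-2g})$ to the next hit of $\partial D(r_{k-g})$.

Let $\P_{k,m}$ be the law of $m$ independent $k$-excursions, modified so that angle and phase are resampled uniformly at the start of every visit. Only pieces contained in visits paint. Each excursion makes $n$ visits with probability $2^{-n-1}$, the visits are i.i.d., and the radial motion is unchanged. Set
\[
Z_k(m)=(1-g/k)^m,\qquad y_k(m)=\sqrt{2gm}-2k .
\]
Thus $Z_k(m)$ is the probability of avoiding $D(r_0)$. Writing $y=y_k(m)$, we have
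\begin{equation}\label{Z}
Z_k(m)\le e^{-2k-2y},\qquad \log Z_k(m)=-\frac{(2k+y)^2}{2k}+O(g)\quad\text{if }y\le k .
\end{equation}
The \emph{core} is $\cC_k=\Gamma\cap D(r_{k-2g}/4)$, and we put $\cC_k'=\Gamma\cap D(r_{k-2g}/2)$. The \emph{$k$th shell} is $\cC_k'\setminus D(r_{k-5g})$. Let $E_k$ be the event that $0$ is the first vacant site of $\cC_k$. A \emph{$k$-functional} is a $[0,1]$-valued function of the visits, the pieces that come within $3\rho$ of $D(r_{k-2g}/2)$, and the strokes of these pieces.

\begin{lemma}\label{decouple}
Let $|x|\le r_{k-2g}$ and $m\le e^{g/3}$. Take $m$ independent $k$-excursions around $x$, each conditioned on its initial and final position and phase. Then for every $k$-functional $\Psi$,
\[
\E\Psi=(1+O(1/k))\,\E_{k,m}\Psi+O(e^{-k})Z_k(m).
\]
\end{lemma}

\begin{proof}
Write $R_0,R_1,R_2$ for $r_{k-2g},r_{k-g},r_k$. Start $W$ at distance $R_1+O(R_0)$ from $0$, in any phase, and stop it on $\partial D(R_0)\cup\partial D(x,R_2)$. We claim that on each circle the final position and phase have density $\frac12+O(e^{-g})$ with respect to the uniform law.

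Each circle is reached first with probability $\frac12+O(e^{-g})$, by the logarithmic martingale. By the Poisson kernel formula, the hitting law of either circle has density $1+O(e^{-g})$, both from the starting point and from the other circle. Subtracting the paths that reach the other circle first proves the claim for the position. The time taken to move distance $R_1/2$ from the start is independent of the point reached. It is $R_1^2$ times a variable whose density has bounded variation, so modulo $\ell$ it has density $1+O(\ell/R_1^2)$. This proves the claim for the phase.

Apply the claim at the start of an excursion and at the end of each visit. An excursion with $n$ visits has, jointly with its final position and phase, density $(1+O(e^{-g}))^{n+1}$ with respect to the ideal visits and an independent uniform endpoint. Summing, the endpoint has density $1+O(e^{-g})$. So for $m$ conditioned excursions with $n$ visits in all, the density with respect to $\P_{k,m}$ is $\exp\{O((m+n)e^{-g})\}$. This is $1+O(1/k)$ if $n\le e^{g/2}$. The other configurations have mass at most $\exp(-ce^{g/2})\le e^{-k}Z_k(m)$ under both laws.

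Finally, a piece on which $\Psi$ depends is contained in a visit unless some visit moves distance $R_0/4$ in time $\ell$. Under $\P_{k,m}$ this has probability at most $CmR_1^2\exp(-cR_0^2/\ell)$, which is absorbed in the error term.
\end{proof}

\begin{lemma}\label{onescale}
Let $C(g+b^2)\le a\le k/2$, and write $Z=Z_k(m)$, $y=y_k(m)$.
\begin{itemize}
\item[(a)] $Z^{1+3b^2/k}\le\P_{k,m}(0\text{ is vacant})\le Z$.
\item[(b)] If $y\ge a$, then $\P_{k,m}(0\text{ and some site of the $k$th shell are vacant})\le e^{-a}Z$.
\item[(c)] If $y\le-a$, then $\P_{k,m}(E_k)\le e^{-a}Z$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $z\in\cC_k'$, and suppose that a visit has reached $D(z,\sqrt\ell/2)$. The next full piece paints the cell of $z$ with probability at least $c/b$. The probability that the visit ends during this trial, or before the next return to that disk, is at most $C/k$. Repeating the trial shows that the visit paints the cell with probability at least $1-Cb/k$. If each visit has probability $p$ of some outcome, then no visit has that outcome with probability $(1+p)^{-m}$. Note that $Z=(1+g/(k-g))^{-m}$.

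A visit reaches $D(\sqrt\ell/2)$ with probability at least $g/(k-g-b^2+1)$. So it paints the cell of $0$ with probability at least $g/(k-g)$, which gives the upper bound in (a). The lower bound holds because $0$ is vacant if $D(r_{2b^2})$ is avoided, and this has probability $(1-g/(k-2b^2))^m$.

For (b), let $z$ be in the shell. Consider the sum of the Green functions of $D(r_{k-g})$ with poles at $0$ and $z$. Its average over $\partial D(r_{k-2g})$ is $2g$. It is at most $k+4g$ on the circles of radius $\sqrt\ell/2$ about the poles. So a visit paints at least one of the two cells with probability at least $2g/(k+C(g+b))$. Both sites are therefore vacant with probability at most $Z^{2-C(g+b)/k}$. Sum over at most $e^{2k}$ sites $z$ and use $Z\le e^{-2k-2a}$.

For (c), the translates $E_k+x$ with $x\in\Gamma\cap D(r_{k-2g}/8)$ are disjoint events. Take $m$ independent $k$-excursions around $0$, and apply Lemma \ref{decouple} with each such $x$ as origin. This gives
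\[
\P_{k,m}(E_k)\le Ce^{-2k+4g+2b^2}+Ce^{-k}Z .
\]
By (\ref{Z}), $Z\ge\exp(-2k+\frac74a-Cg)$, and (c) follows.
\end{proof}

Thus, when $0$ is the first vacant site, the excursion counts must stay above a barrier, and when they stay well above it no distant site is vacant. To exploit this we describe the counts at all scales.

Let $j$ be a scale with $k^{1/200}\le j\le k/2$, and suppose $|y_k(m)|\le k^{2/3}$. Put
\[
h=h_j=j^{2/5},\qquad \epsilon_j=\exp(-j^{1/3}),\qquad k'=k-g_k .
\]
A quantity is \emph{negligible} if it is at most $k^C\exp(-cj^{2/5})$. It is then at most $\epsilon_j$. The \emph{inner scales} are the integers $i\in[j,k-2g_k-1]$. Under $\P_{k,m}$, let $m_i$ be the number of $i$-excursions and let $y_i=y_i(m_i)$. In its intrinsic clock, $\log|W|+b^2$ is a linear Brownian motion. Let $L(s)$ be its total local time at level $s$, and set $Y(s)=\sqrt{L(s)}-2s$. Let $\Q$ be $\P_{k,m}$ conditioned on avoiding $D(r_0)$.

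\begin{lemma}\label{radial}
\begin{itemize}
\item[(a)] Let $i$ be an inner scale, let $\Psi$ be an $i$-functional, and put $f(n)=\E_{i,n}\Psi/Z_i(n)$. If $H\in[0,1]$ depends on the local times and counts at levels at least $i$, then
\[
\E_{k,m}[H\Psi]/Z_k(m)=(1+O(1/i))\,\Q[Hf(m_i)]+\text{negligible}.
\]
\item[(b)] Under $\Q$, given $(L(s))_{s\ge i}$, the count $m_i$ is Poisson with mean $L(i)(\frac1{2g_i}-\frac1{2i})$.
\item[(c)] Given $Y(k')$ with $|Y(k')|\le2k^{2/3}$, the $\Q$-probability of any event for $(Y(s))_{j\le s\le k'}$ equals its probability for a Brownian bridge from $0$ at $s=0$ to $Y(k')$ at $s=k'$, up to a factor $1+O(j^{-3/10})$ and a negligible additive error.
\item[(d)] Outside an event of negligible $\Q$-probability, $|Y(k')-y_k(m)|\le h/2$, and $|y_i-Y(s)|\le h/2$ for all inner $i$ and all $s\in[i,\min(i+3g_k,k')]$.
\end{itemize}
\end{lemma}

\begin{proof}
The number of $i$-excursions in a $k$-excursion is dominated by a geometric variable of mean $k$. Hence $\P_{k,m}(m_i>k^6)\le e^{-k^2}$, while $Z_k(m)\ge e^{-5k}$ and $k^6\le e^{g_i/3}$. Condition on the path outside the $i$-excursions and apply Lemma \ref{decouple}. Since $Z_i(m_i)$ is the probability of avoiding $D(r_0)$ given the radial motion outside these excursions, we obtain (a).

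Given $L(i)$, the downward excursions from level $i$ form a Poisson process in which depth greater than $d$ has intensity $L(i)/(2d)$. The conditioning removes those of depth at least $i$. This is (b).

By the Ray--Knight theorem \cite[Chapter XI]{RY}, $u\mapsto L(k'-u)$ is a squared Bessel process of dimension $0$ under $\P_{k,m}$. The law $\Q$ is its Doob transform by $\exp(-L(s)/2s)$, where $s=k'-u$. Under $\Q$, with $\beta$ a Brownian motion,
\[
dY=d\beta-\frac{Y}{s}\,du-\frac{du}{2(2s+Y)} .
\]
Without the last term this is the equation of the bridge. Stop when $|Y(s)|=s$ or $s=j$. The Girsanov martingale for the last term has quadratic variation at most $\int_j^\infty ds/(4s^2)=1/(4j)$. Under either law it therefore exceeds $j^{-3/10}$ in absolute value with negligible probability. For the bridge, $Y(s)/s$ is a Brownian motion in the time $1/s-1/k'$, so stopping before $s=j$ has probability at most $2e^{-j/8}$. This proves (c).

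Under $\Q$, $L(k')$ is a sum of $m$ independent exponentials of mean $2g_kk'/k$. Gamma and Poisson tail bounds show that $|Y(k')-y_k(m)|$, and $|y_i-Y(i)|$ on $\{|Y(i)|\le i\}$, exceed $Cg_k+h/8$ with probability at most $C\exp(-ch^2/g_k)$. Before the stopping time the drift of $Y$ is bounded, so the same estimate holds for the oscillation of $Y$ over an interval of length $3g_k$. A union bound gives (d).
\end{proof}

\subsection{A ratio limit theorem}

Let $\Phi$ be a $j$-functional that vanishes unless $0$ is vacant. By Lemma \ref{onescale}(a), $f(n)=\E_{j,n}\Phi/Z_j(n)$ lies in $[0,1]$. Let $\mathsf Y$ be normal with mean $0$ and variance $j$. Given $\mathsf Y$, let $\mathsf n$ be Poisson with mean $(2j+\mathsf Y)_+^2(\frac1{2g_j}-\frac1{2j})$. Define
\[
\gamma_j^\pm(\Phi)=2\,\E\left[f(\mathsf n)(\mathsf Y\pm h_j)_+\right]\le C\sqrt j .
\]
Call a pair of scales $(j,k)$ a \emph{step} if $k^{1/200}\le j\le k^{1/100}$.

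\begin{lemma}\label{ballot}
If $(j,k)$ is a step and $y=y_k(m)$ satisfies $|y|\le k^{2/3}$, then
\begin{align*}
\frac{\E_{k,m}[\Phi;E_k]}{Z_k(m)}&\le(1+j^{-1/4})\,\gamma_j^+(\Phi)\frac{(y+2h_j)_+}{k}+\epsilon_j,\\
\frac{\E_{k,m}[\Phi;\ \cC_k'\setminus\cC_j\text{ has no vacant site}]}{Z_k(m)}&\ge(1-j^{-1/4})\,\gamma_j^-(\Phi)\frac{(y-2h_j)_+}{k}-\epsilon_j .
\end{align*}
\end{lemma}

\begin{proof}
If $Y(s)\le-h$ for some $s\in[j,k']$, then $s\in[i,i+3g_k]$ for an inner scale $i$. By Lemma \ref{radial}(d) we have $y_i\le-h/2$, outside an event of negligible $\Q$-probability. Since $E_k\subset E_i$, Lemmas \ref{radial}(a) and \ref{onescale}(c) show that this case makes a negligible contribution to the first ratio. So for the upper bound we may replace $E_k$ by $\{Y>-h\text{ on }[j,k']\}$.

For the lower bound we may assume $y\ge2h$. The set $\cC_k'\setminus\cC_j$ is covered by the $k$th shell and the shells of the inner scales. If $Y(i)>h$, then $y_i\ge h/2$ outside an event of negligible $\Q$-probability. So by Lemmas \ref{radial}(a) and \ref{onescale}(b), we may replace the event in the second ratio by $\{Y>h\text{ on }[j,k']\}$.

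Both barrier expectations are evaluated by Lemma \ref{radial}(a)--(c) at scale $j$. Put $y'=Y(k')$, which we may assume is within $h/2$ of $y$. For the bridge, $Y(j)$ is normal with mean $y'j/k'$ and variance $j(1-j/k')$. Its mass outside $[-j,j]$ is negligible. On that interval its density is $1+O(k^{-1/4})$ times the density of $\mathsf Y$. Given $Y(j)=z\in[-j,j]$, the bridge stays above $\mp h$ with probability
\[
1-\exp\Big(-\frac{2(y'\pm h)_+(z\pm h)_+}{k'-j}\Big)=(1+O(k^{-1/4}))\frac{2(y'\pm h)_+(z\pm h)_+}{k}.
\]
Integrating over $z$ gives both inequalities.
\end{proof}

For a local functional $\varphi\in[0,1]$ and $r\in(0,\infty]$, define
\[
\Phi_k=\varphi\,\1_{E_k}\1\{\text{all vacant sites of $\cC_k$ lie in }D(r)\}.
\]
This is a $k$-functional once $k$ is large. Call $(k,m)$ \emph{good} if $k^{1/200}\le y_k(m)\le k^{2/3}$.

\begin{lemma}\label{ratio}
\begin{itemize}
\item[(a)] For a fixed brush there are numbers $\gamma(\varphi,r)$ such that, uniformly over good pairs as $k\to\infty$,
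\[
\E_{k,m}\Phi_k=(\gamma(\varphi,r)+o(1))\,Z_k(m)\,y_k(m)/k .
\]
Moreover $\gamma(1,r)\to\gamma(1,\infty)$ as $r\to\infty$.
\item[(b)] If $(k,m)$ is good and $k\ge b^{C_1}$, then $\P_{k,m}(E_k)\ge\exp(-b^{1001})Z_k(m)y_k(m)/k$.
\item[(c)] If $(k,m)$ is good and $b^{C_1}\le u\le k$, then $\P_{k,m}(\cA_u\mid E_k)\le\exp(-u^{c_1})$.
\end{itemize}
\end{lemma}

\begin{proof}
For $j<k$ we have
\[
\Phi_j\1\{\cC_k'\setminus\cC_j\text{ has no vacant site}\}\le\Phi_k\le\Phi_j\1_{E_k}.
\]
So Lemma \ref{ballot} bounds $\E_{k,m}\Phi_k/Z_k(m)$ on both sides in terms of $\gamma_j^\pm=\gamma_j^\pm(\Phi_j)$. We insert these bounds in the definition of $\gamma_k^\pm$. There $|\mathsf Y|\le k^{3/5}$ and $|y_k(\mathsf n)-\mathsf Y|\le h_k$, except with probability $\exp(-ck^{1/5})$, and $2\E\mathsf Y_+^2=k$. For every step we obtain
\begin{equation}\label{rec}
\gamma_k^+\le(1+2j^{-1/4})\gamma_j^++k\epsilon_j,\qquad
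\gamma_k^-\ge(1-2j^{-1/4})\gamma_j^--k\epsilon_j .
\end{equation}

(a) Take $j=\lfloor k^{1/100}\rfloor$ and use $\gamma_j^+\le C\sqrt j$. Then $\gamma_k^+\le Ck^{1/200}$. The upper bound of Lemma \ref{ballot} also gives $\E f(\mathsf n)\le Ck^{1/200-1/2}$ at scale $k$, so
\[
\gamma_k^+-\gamma_k^-\le4h_k\,\E f(\mathsf n)\le k^{-1/20}.
\]
With (\ref{rec}), these two estimates give $|\gamma_k^+-\gamma_j^+|\le Cj^{-1/20}$ for every step with $j$ large. If $j\le j'\le j^2$, then $(j,j^{200})$ and $(j',j^{200})$ are both steps, so $|\gamma_{j'}^+-\gamma_j^+|\le Cj^{-1/20}$. Summing along $j,j^2,j^4,\dots$ shows that $\gamma_j^\pm$ have a common limit $\gamma(\varphi,r)$, with
\begin{equation}\label{rate}
|\gamma_j^\pm-\gamma(\varphi,r)|\le Cj^{-1/20}.
\end{equation}
The asymptotic formula follows from Lemma \ref{ballot} with $j=\lfloor k^{1/100}\rfloor$, because $h_j\le k^{1/250}=o(y_k(m))$. For $\varphi=1$, (\ref{rate}) is uniform in $r$, and $\Phi_j$ does not depend on $r$ once $\cC_j\subset D(r)$. Hence $\gamma(1,r)\to\gamma(1,\infty)$.

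(b) We first prove a crude bound. Let $k\ge b^{1000}$ and $j=\lfloor k^{1/100}\rfloor$. Lemma \ref{onescale}(a) gives $\gamma_j^-(\1\{0\text{ is vacant}\})\ge e^{-15b^2}$. Suppose $\sqrt k\le y_k(m)\le4\sqrt k$. By Lemma \ref{ballot}, with probability at least $e^{-15b^2}Z_k(m)/k$, the site $0$ is vacant and $\cC_k'\setminus\cC_j$ has no vacant site. On that event $E_k+x$ occurs for one of the at most $e^{2j}$ sites $x\in\cC_j$. Comparing translates by Lemma \ref{decouple}, we get $\P_{k,m}(E_k)\ge e^{-3j}Z_k(m)$. Therefore
\begin{equation}\label{crude}
\gamma_k^-(\1_{E_k})\ge\exp(-3k^{1/100})\qquad\text{for }k\ge b^{1000}.
\end{equation}
Now start from $k\ge b^{C_1}$ and apply $k\mapsto\lfloor k^{1/100}\rfloor$ until reaching a scale $j\in[b^{1000},b^{100000})$. Use Lemma \ref{ballot} for the first step, (\ref{rec}) for the others, and (\ref{crude}) at $j$. The factors multiply to at least $c$. The additive errors sum to at most $j^C\epsilon_j$, which is much smaller than (\ref{crude}) at $j$. This proves (b).

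(c) Descend in the same way to the first scale $j\le u^{1/10}$. Then $j\ge u^{1/1000}-1$. The expected number of pieces that start in $D(4\rho)$ during a visit at scale $j$ is at most $Cj\rho^2/\ell$, from any starting point. By Kac's formula this number has an exponential moment on the same scale. If $n\le j^2$, then $n$ excursions make more than $j^3$ visits with probability at most $e^{-cj^3}$. Hence
\[
\P_{j,n}(\cA_u)\le e^{-cj^3}+2^{j^3}e^{-cu/j}+Cj^3\rho^2e^{-u}\le e^{-j^2}.
\]
When $y_j(n)\le j$ we have $n\le j^2$ and $Z_j(n)\ge e^{-5j}$. Also $\P(y_j(\mathsf n)>j)\le e^{-cj}$. So $\gamma_j^+(\1_{\cA_u\cap E_j})\le e^{-cj}$. By (\ref{rec}) and Lemma \ref{ballot},
\[
\P_{k,m}(\cA_u\cap E_k)\le\exp(-j^{1/4})Z_k(m)y_k(m)/k .
\]
Dividing by the bound in (b) proves (c), with $c_1=1/5000$ and $C_1$ large.
\end{proof}

\subsection{Proof of Lemma \ref{last}}

We define $\Lambda(\varphi,r)=\gamma(\varphi,r)/\gamma(1,\infty)$ and extend it linearly. By Lemma \ref{ratio}, it has all the stated properties that do not involve $N$. It remains to transfer the estimates to the torus.

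Throughout, $b\le(\log K)^2$ and $t$ is within $O(N^2)$ of $\cW$. We discard events of probability $O(N^{-100})$. In particular, all pieces have diameter at most $\sqrt N$. Let $O_i$ be the event that no site outside $D(2r_i)$ is vacant. For $i\ge0.9K$, this event is determined by the pieces that do not overlap an $i$-excursion.

\smallskip
\noindent\emph{Step 1: counting excursions.} Let $3\log K\le K-k\le K^{1/10}$, and put $\Delta=K-k+g+b^2$. Let $\tau(t)$ be the time at which $W$ has spent time $t$ outside $D(r_k)$. By (\ref{occ}) we may assume $t\le\tau(t)\le t+N^2$. A change of variables then gives, for any process $\Psi_t\in[0,1]$,
\begin{equation}\label{clock}
\int_{t_1+N^2}^{t_2}\Psi_t\1\{W_t\notin D(r_k)\}\,dt\le\int_{t_1}^{t_2}\Psi_{\tau(t)}\,dt\le\int_{t_1}^{t_2+N^2}\Psi_t\,dt .
\end{equation}
This clock does not run during $i$-excursions with $i\le k$. Hence, given the rest of the path up to $\tau(t)$, these excursions are independent and conditioned only on their initial and final positions and phases. So Lemma \ref{decouple} applies to them. We write $m_i$ for their number and $y_i=y_i(m_i)$.

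By (\ref{green}), the time between the ends of consecutive $k$-excursions has conditional mean $N^2g/\lambda+O(r_k^2)$. The expected time to complete the next excursion is at most $CN^2\Delta$ from any point, so these times have exponential tails on that scale. Bernstein's inequality for martingales gives, from any start and for $1\le d\le K$,
\begin{equation}\label{conc}
\P\left(|\sqrt{2gm_k}-x(t)|>d\right)\le C\exp(-cgd^2/\Delta^2).
\end{equation}
Indeed, such a deviation forces a sum of $O(K^2/g)$ of these times to differ from its mean by at least $cdKN^2$. We discard deviations larger than $K$. By (\ref{Z}) and (\ref{conc}),
\begin{equation}\label{meanZ}
\left(\E Z_k(m_k)^2\right)^{1/2}\le N^{-2}\exp\{-2(x(t)-2K)+C\Delta^2\}.
\end{equation}

\smallskip
\noindent\emph{Step 2: proof of (a).} Take $k=\lfloor K-3\log K\rfloor$. A site that is vacant at time $t$ is vacant at time $\tau(t-N^2)$. So (\ref{meanZ}) and Lemmas \ref{decouple} and \ref{onescale}(a) give, from any start,
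\[
\P(0\in V_t)\le N^{-2}\exp\{-2(x(t)-2K)+(\log K)^9\}.
\]
Summing over sites gives $F(t_+)\to1$. Put $k_N=\lfloor K-K^{1/20}\rfloor$. The point $W_0$ is uniform, and $W_t$ has density $O(N^{-2})$ given the past at time $t-N^2$. Therefore
\begin{equation}\label{ends}
N^2\,\P\left(0\in V_t,\ W_0\text{ or }W_t\text{ lies in }D(r_{k_N})\right)\le\exp(-K^{1/20}).
\end{equation}
Since $r^*\le r_{k_N}$, this proves the last assertion of (a).

For $F(t_-)$, take $k=\lfloor K-K^{1/100}/4\rfloor$. The $\P_{k,m}$-probability that $\cC_k$ has a vacant site is nonincreasing in $m$. At the smallest good $m$ we bound it below by summing the disjoint translates of $E_k$, as in Lemma \ref{onescale}(c). By Lemma \ref{ratio}(b) and (\ref{Z}), it is at least $\exp(-3K^{1/200})$ there, and hence whenever $y_k(m)\le0$.

For $t\in[t_-,t_-+N^2]$, (\ref{conc}) shows that $y_k\le0$ with probability $1-o(1)$. Also $\P(O_k)\ge F(t_-)$. By Lemma \ref{decouple},
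\[
\P(\emptyset\ne V_{\tau(t)}\subset D(2r_k))\ge(F(t_-)-o(1))\exp(-4K^{1/200}).
\]
At a deterministic time, translation invariance bounds the probability of this event by $Cr_k^2/N^2\le C\exp(-K^{1/100}/2)$. Now (\ref{clock}) forces $F(t_-)\to0$.

\smallskip
\noindent\emph{Step 3: finding a good scale.} From now on $k=k_N$. We work at time $\tau(t)$, on the event $W_0\notin D(r_k)$. The \emph{test scales} are $k-n\lceil K^{0.84}\rceil$ for $1\le n\le K^{0.15}$. The smallest one, $i_*$, satisfies $\Gamma\cap D(r^*)\subset\cC_{i_*}$. Let $J$ be the largest test scale with $|y_J|>K^{0.41}$. Call it \emph{successful} if $K^{0.41}<y_J\le K^{0.6}$. In that case $(J,m_J)$ is good. The event that $J$ equals $i$ and is successful is determined by the path outside the $i$-excursions.

Let $\mathcal B$ be the event that $0$ is vacant and one of the following holds:
\begin{itemize}
\item[1.] $|y_i|\le K^{0.41}$ at every test scale, or $y_i>K^{0.6}$ at some test scale;
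\item[2.] at some test scale, $y_i<-K^{0.41}$ and $E_i$ occurs;
\item[3.] at some test scale, $y_i>K^{0.41}$ and $D(2r_i)\setminus\cC_i$ contains a vacant site.
\end{itemize}
We claim that $\P_{k,m}(\mathcal B)\le C\exp(-K^{0.15})Z_k(m)$ if $|y_k(m)|\le\sqrt K$. Apply Lemma \ref{radial} with $j=\lfloor k/2\rfloor$, so that $h\le K^{0.4}$. Between consecutive test scales the bridge has conditional standard deviation at least $cK^{0.42}$. So it lies in $[-2K^{0.41},2K^{0.41}]$ at all of them with probability at most $\exp(-K^{0.15})$. It exceeds $K^{0.6}/2$ with probability at most $\exp(-cK^{0.2})$. This handles case 1. Case 2 is negligible by Lemma \ref{onescale}(c). In case 3, the vacant site lies in the shell of a scale $i'\in[i,i+3g_k]$. By Lemma \ref{radial}(d) we may assume $y_{i'}\ge h$, and then Lemma \ref{onescale}(b) applies. The claim follows.

We now average over $m_k$, using Lemma \ref{decouple} and (\ref{meanZ}) with $\Delta\le2K^{1/20}$. The values with $|y_k|>\sqrt K$ are handled by Lemma \ref{onescale}(a), (\ref{conc}) and the Cauchy--Schwarz inequality. This gives
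\begin{equation}\label{bad}
N^2\,\P(\mathcal B,\ W_0\notin D(r_k))\le\exp(-K^{0.14}).
\end{equation}

\smallskip
\noindent\emph{Step 4: proof of (b) and (c).} Let $0\le\varphi\le1$ and $r\le\infty$. Define, at time $\tau(t)$,
\[
w(t;\varphi,r)=N^2\,\E[\Phi_J;\ J\text{ is successful},\ O_J,\ W_0\notin D(r_k)],
\]
and put $w(t)=w(t;1,\infty)$. Outside $\mathcal B$, writing $V=V_{\tau(t)}$, we have
\[
\Phi_{i_*}\1\{V\subset\cC_{i_*}\}\le\Phi_J\1\{J\text{ is successful}\}\1_{O_J}\le\Phi_k\1\{V\subset\cC_k\}.
\]
To see the first inequality, note that if its left side is nonzero, then $E_i$ and $O_i$ hold at every test scale. Since cases 1 and 2 are excluded, $J$ is successful, and $\Phi_J=\Phi_{i_*}$. For the second, excluding case 3 gives $V\subset\cC_J$, so that $\Phi_k=\Phi_J$.

Combining this with (\ref{clock}), (\ref{ends}) and (\ref{bad}), we get
\begin{equation}\label{sandwich}
\int_{t_1+N^2}^{t_2}M_t(\varphi,r\wedge r^*)\,dt-\mathcal E\le\int_{t_1}^{t_2}w(t;\varphi,r)\,dt\le\int_{t_1}^{t_2+N^2}M_t(\varphi,r\wedge r_k)\,dt+\mathcal E,
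\end{equation}
where $\mathcal E=C(t_2-t_1+N^2)\exp(-K^{1/20})$. Since $M_t(1,r_k)\le1$, it follows that $\int_Iw\le2(|I|+N^2)$.

Finally, split according to the value $i$ of $J$, condition on the path and strokes outside the $i$-excursions, and apply Lemma \ref{decouple}. By Lemma \ref{ratio}(b), its additive error is at most $e^{-K/4}\P_{i,m_i}(E_i)$. For a fixed brush, Lemma \ref{ratio}(a) therefore gives
\[
w(t;\varphi,r)=(\Lambda(\varphi,r)+o(1))\,w(t)
\]
uniformly in $t$. Together with (\ref{sandwich}), this proves (b). In the same way, Lemma \ref{ratio}(c) gives
\[
w(t;\1_{\cA_u},\infty)\le C\exp(-u^{c_1})\,w(t)
\]
for $b^{C_1}\le u\le K/2$, uniformly over brushes with $b\le(\log K)^2$. Apply the first inequality of (\ref{sandwich}) to $I$ extended by $N^2$ on the left. Since $7\rho\le r^*$, this proves (c). \qed

\begin{thebibliography}{99}

\bibitem{Abe} Y. Abe, \emph{Second-order term of cover time for planar simple random walk}, J. Theoret. Probab. \textbf{34} (2021).

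\bibitem{AG} M. Aizenman and G. Grimmett, \emph{Strict monotonicity for critical points in percolation and ferromagnetic models}, J. Stat. Phys. \textbf{63} (1991).

\bibitem{BK} D. Belius and N. Kistler, \emph{The subleading order of two dimensional cover times}, Probab. Theory Related Fields \textbf{167} (2017).

\bibitem{BRZ} D. Belius, J. Rosen and O. Zeitouni, \emph{Tightness for the cover time of the two dimensional sphere}, Probab. Theory Related Fields \textbf{176} (2020).

\bibitem{Bramson} M. Bramson, \emph{Maximal displacement of branching Brownian motion}, Comm. Pure Appl. Math. \textbf{31} (1978).

\bibitem{BS} L. Bunimovich and Ya. Sinai, \emph{Statistical properties of Lorentz gas with periodic configuration of scatterers}, Comm. Math. Phys. \textbf{78} (1981).

\bibitem{Chernov} N. Chernov, \emph{Advanced statistical properties of dispersing billiards}, J. Stat. Phys. \textbf{122} (2006).

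\bibitem{CDKM} C. Cuny, J. Dedecker, A. Korepanov and F. Merlev\`ede, \emph{Rates in almost sure invariance principle for nonuniformly hyperbolic maps}, arXiv:2307.12714.

\bibitem{DPRZ} A. Dembo, Y. Peres, J. Rosen and O. Zeitouni, \emph{Cover times for Brownian motion and random walks in two dimensions}, Ann. of Math. \textbf{160} (2004).

\bibitem{DRZ} A. Dembo, J. Rosen and O. Zeitouni, \emph{Limit law for Brownian cover time of the two-dimensional torus}, preprint, arXiv:2610.03555.

\bibitem{DSV} D. Dolgopyat, D. Sz\'asz and T. Varj\'u, \emph{Recurrence properties of planar Lorentz process}, Duke Math. J. \textbf{142} (2008).

\bibitem{ET} P. Erd\H{o}s and S. J. Taylor, \emph{Some problems concerning the structure of random walk paths}, Acta Math. Acad. Sci. Hungar. \textbf{11} (1960).

\bibitem{GPS} C. Garban, G. Pete and O. Schramm, \emph{Pivotal, cluster, and interface measures for critical planar percolation}, J. Amer. Math. Soc. \textbf{26} (2013).

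\bibitem{HP} J. B. Hough and Y. Peres, \emph{An LIL for cover times of disks by planar random walk and Wiener sausage}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\bibitem{Kor} A. Korepanov, \emph{Rates in almost sure invariance principle for dynamical systems with some hyperbolicity}, Comm. Math. Phys. \textbf{363} (2018).

\bibitem{Lalley} S. Lalley, \emph{Regenerative representation for one-dimensional Gibbs states}, Ann. Probab. \textbf{14} (1986).

\bibitem{Lawler} G. Lawler, \emph{On the covering time of a disc by simple random walk in two dimensions}, Seminar on Stochastic Processes 1992, Birkh\"auser, 1993.

\bibitem{LL} G. Lawler and V. Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.

\bibitem{LS} O. Louidor and S. Saglietti, \emph{A limit in law for the cover time and last visited vertex of wired planar domains}, preprint, arXiv:2602.21277.

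\bibitem{Pene09} F. P\`ene, \emph{Asymptotic of the number of obstacles visited by the planar Lorentz process}, Discrete Contin. Dyn. Syst. \textbf{24} (2009).

\bibitem{Pene19} F. P\`ene, \emph{Mixing and decorrelation in infinite measure: the case of the periodic Sinai billiard}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{55} (2019), arXiv:1706.04461.

\bibitem{RY} D. Revuz and M. Yor, \emph{Continuous Martingales and Brownian Motion}, third edition, Springer, 1999.

\bibitem{SV} D. Sz\'asz and T. Varj\'u, \emph{Local limit theorem for the Lorentz process and its recurrence in the plane}, Ergodic Theory Dynam. Systems \textbf{24} (2004).

\bibitem{Young} L.-S. Young, \emph{Statistical properties of dynamical systems with some hyperbolicity}, Ann. of Math. \textbf{147} (1998).

\bibitem{Zhou} Y. Zhou, \emph{A limit law for the cover time of the two-dimensional discrete torus}, preprint, arXiv:2610.01852.

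\end{thebibliography}

\end{document}
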